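\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\calclayout
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Tors}{Tors}

\title{The knot complement problem in fibered 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in a closed oriented 3-manifold that fibers over the circle, a nontrivial Dehn surgery on a nontrivial knot never gives back the same oriented manifold. This settles Gordon's oriented knot complement conjecture for all closed surface bundles, and hence for a finite cover of every closed hyperbolic 3-manifold. The proof uses Casson-Gordon signatures to show that the surgery cobordism stays definite in finite covers, and correction terms to diagonalize the resulting lattices.
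\end{abstract}

\maketitle

\section{Introduction}

The question of whether a knot can be recovered from its complement goes back to Tietze, and has been answered in only a few families of 3-manifolds. The standard approach is through Dehn surgery. A homeomorphism between the exteriors of two knots in $Y$ either preserves meridians, and so extends over $Y$, or else exhibits $Y$ as a nontrivial surgery on each knot. The model result is due to Gordon and Luecke.

\begin{thm}[\cite{GL89}]\label{gl}
No nontrivial surgery on a nontrivial knot in $S^3$ yields $S^3$.
\end{thm}

Gordon conjectured that the resulting uniqueness holds in every 3-manifold (\cite{Gor91}; Problem 1.81(D) of \cite{Kir97}).\footnote{Throughout, manifolds are smooth and oriented, and homeomorphisms preserve orientation. Without this requirement the conjecture is false \cite{Mat92}. A knot is \emph{trivial} if it bounds an embedded disc, and a \emph{fibered 3-manifold} is a closed connected 3-manifold that fibers over $S^1$.}

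\begin{conj}\label{okcc}
If two knots in a closed 3-manifold $Y$ have homeomorphic exteriors, then some homeomorphism of $Y$ takes one knot to the other.
\end{conj}

The case of $S^1\times S^2$ follows from work of Gabai \cite{Gab87}. Two further families were settled recently, by Cremaschi and Yarmola and by Lee.

\begin{thm}[\cite{CY24}]\label{cy}
Conjecture~\ref{okcc} holds for orientable circle bundles over closed surfaces of genus at least two.
\end{thm}

\begin{thm}[\cite{Lee26}]\label{lee}
Conjecture~\ref{okcc} holds for elliptic 3-manifolds.
\end{thm}

Other results place a hypothesis on the knot. Gainullin treats null-homologous knots in L-spaces \cite{Gai18}, and Daemi and Lidman treat null-homotopic knots under a condition on $\pi_1(Y)$ \cite{DL}. When $b_1(Y)>0$, Lackenby excludes all sufficiently large surgeries on a null-homotopic knot with irreducible atoroidal exterior \cite{Lac97}. For null-homologous knots in such manifolds there are also obstructions from the Thurston norm \cite{Ni11b} and from the Casson-Walker-Lescop invariant \cite{IJT26}.

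The manifolds in Theorems~\ref{cy} and~\ref{lee} are all Seifert fibered, and to our knowledge Conjecture~\ref{okcc} has been open for every hyperbolic surface bundle. We prove it for all surface bundles, with no hypothesis on the knot, the monodromy or the first Betti number.

\begin{thm}\label{main}
Let $Y$ be a fibered 3-manifold. Then no nontrivial surgery on a nontrivial knot in $Y$ yields a manifold homeomorphic to $Y$.
\end{thm}

\begin{cor}
Conjecture~\ref{okcc} holds for every fibered 3-manifold. In particular, every closed hyperbolic 3-manifold has a finite cover for which Conjecture~\ref{okcc} holds.
\end{cor}

\begin{proof}
If a homeomorphism of exteriors preserves meridians, it extends over $Y$. If it does not, then both knots are trivial by Theorem~\ref{main}, and so are isotopic. The second statement follows from Agol's virtual fibering theorem \cite{Ago13}.
\end{proof}

Most of our argument applies to an arbitrary closed connected 3-manifold $Y$. Let $H=H_1(Y)/\Tors$, and let $Y_m$ be the cover of $Y$ with deck group $H/mH$.

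\begin{thm}\label{general}
Suppose that a nontrivial surgery on $K\subset Y$ yields a manifold homeomorphic to $Y$. Then $K$ lifts to every $Y_m$, and there is an integer $e>0$ such that for all $m$:
\begin{enumerate}
\item the lifts of $K$ have order dividing $e$ in $H_1(Y_m)$;
\item if $\ell$ is a prime not dividing $e$, then every homomorphism from $\pi_1(Y_m)$ to a finite $\ell$-group kills the lifts of $K$.
\end{enumerate}
\end{thm}

Our starting point is an idea from Miller's classification of the topologically slice 3-strand pretzel knots \cite[\S4.2]{Mil17}. There a Casson-Gordon signature is bounded by the dimension of a twisted homology group, while a surgery computation shows that it is divisible by a larger number. It therefore vanishes, and an inequality becomes an exact equation. We apply this to the change in Casson-Gordon signatures across a surgery, where the exact equation says that the surgery cobordism remains definite in certain finite covers. Since the two ends of each cover are homeomorphic, we can stack arbitrarily many copies of it, and the lattice of a long stack turns out to be almost diagonal.

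Several other ingredients have precedents. Boyer and Lines introduced the total Casson-Gordon invariant into the study of cosmetic surgery \cite{BL90}. Definite cobordisms from a manifold to itself are used for that problem in \cite{DLM24}, and Donaldson's theorem is applied to cyclic covers in \cite{FHMT07}. Kalfagianni's theorem on cosmetic crossings of fibered knots \cite{Kal12} is an earlier analogue of Theorem~\ref{main}, proved by different methods.

One would next like to remove the fibering hypothesis, and here our methods fall short. Theorem~\ref{general} says nothing about integer homology spheres. Nor does virtual fibering help directly, since $K$ need not lift to a fibered cover of $Y$.

\section{Casson-Gordon signatures of covers and fillings}

Let $Z$ be a closed 3-manifold and $\chi\colon H_1(Z)\to\C^*$ a character of finite order. For some $k>0$, the union of $k$ copies of $Z$ bounds a 4-manifold $W$ over which $\chi$ extends with finite order. Write $\sigma_\chi(W)$ for the signature of the intersection form on $H_2(W;\C_\chi)$. The \emph{Casson-Gordon signature}
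\[
\sigma(Z,\chi)=\tfrac1k\left(\sigma(W)-\sigma_\chi(W)\right)
\]
does not depend on $W$ \cite{CG78}. For any compact 4-manifold $W$ with a character of finite order, Novikov additivity then gives
\begin{equation}\label{cgformula}
\sigma(W)-\sigma_\chi(W)=\sigma(\partial W,\chi),
\end{equation}
where the right side is summed over the boundary components.

The same construction applies to a regular cover $\wt Z\to Z$ with any finite deck group $G$, since $\Omega_3(BG)$ is finite and the signature of a closed 4-manifold is multiplicative under covers. It gives an invariant $\sigma(\wt Z\to Z)$ of the cover such that
\begin{equation}\label{totalformula}
|G|\,\sigma(W)-\sigma(\wt W)=\sigma(\partial\wt W\to\partial W)
\end{equation}
for every $G$-cover $\wt W\to W$.

\begin{defn}
A \emph{trace} from $Z$ to $Z'$ is a cobordism $X$ between closed connected 3-manifolds, obtained by attaching some number $r$ of 2-handles to $Z\times I$. It is \emph{definite} if $\sigma(X)=-r$.
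\end{defn}

The subgroup $H_2(Z)$ of $H_2(X)$ lies in the radical of the intersection form, and the quotient embeds in $H_2(X,Z)\cong\Z^r$. So the form has rank at most $r$, and the same holds with twisted coefficients. A trace is definite iff its attaching link is rationally null-homologous with negative definite rational linking matrix. A composite of traces is a trace, and it is definite iff each piece is. Finally, a definite trace read upside down is a definite trace from $-Z'$ to $-Z$.

\begin{lem}\label{lift}
Let $X$ be a definite trace from $Z$ to $Z'$, and let $\wt X$ be a connected finite regular cover of $X$. If some homeomorphism $Z'\to Z$ lifts to a homeomorphism of the induced covers, then $\wt X$ is a definite trace.
\end{lem}

\begin{proof}
Let $G$ be the deck group. The ends of $\wt X$ are connected, because both ends of $X$ are $\pi_1$-surjective. So $\wt X$ is a trace with $|G|r$ handles. The two boundary terms in \eqref{totalformula} cancel, giving $\sigma(\wt X)=-|G|r$.
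\end{proof}

We will also meet characters that do not extend over the trace of a surgery. Let $M$ be a compact connected 3-manifold whose boundary is a torus. Let $\lambda$ be a primitive class spanning the kernel of $H_1(\partial M;\Q)\to H_1(M;\Q)$, and extend it to a basis $\mu,\lambda$ of $H_1(\partial M)$. Consider two slopes
\begin{equation}\label{slopes}
\alpha=p\mu+q\lambda,\qquad \beta=\alpha+n\lambda,\qquad p,n>0.
\end{equation}
Let $U$ be the solid torus with oriented boundary $\partial M$ in which $\lambda$ bounds a disc. For each character $\psi$ of $H_1(\partial M)/\langle\alpha,\lambda\rangle\cong\Z_p$, define
\[
D(\psi)=\sigma(U(\beta),\psi)-\sigma(U(\alpha),\psi),\qquad\text{and let}\qquad S=\sum_{\psi\neq1}D(\psi).
\]

\begin{prop}\label{local}
Let $\chi$ be a finite order character of $H_1(M)$ that is trivial on $\alpha$ and $\lambda$, and whose restriction $\psi$ to $\partial M$ is nontrivial. Then
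\[
\sigma(M(\beta),\chi)-\sigma(M(\alpha),\chi)=D(\psi).
\]
Moreover, if $3\nmid p$ or $3\mid n$, then $S$ is an even integer.
\end{prop}

\begin{proof}
Glue $M(\alpha)\times I$ to $M(\beta)\times I$ along a copy of $M$ in one end of each. The result $W$ has boundary $M(\beta)\sqcup-M(\alpha)\sqcup L$, where $L$ is the union of the two filling solid tori, and $\chi$ extends over $W$. The two solid tori and $\partial M$ are acyclic with coefficients in $\C_\chi$. So $H_2(W;\C_\chi)$ comes from $M$, hence from $\partial W$, and $\sigma_\chi(W)=0$. By Wall's non-additivity theorem \cite{Wal69}, $\sigma(W)$ depends only on the slopes $\alpha,\beta,\lambda$ on the oriented torus. By \eqref{cgformula}, the difference in the statement equals $\sigma(W)-\sigma(L,\psi)$, which is unchanged when we replace $M$ by $U$.

The sum of the Casson-Gordon signatures of the lens space $U(p\mu+q\lambda)$ is $\pm4p\,s(q,p)$, with a sign depending only on the orientation (see \cite{BL90}). Here
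\[
s(q,p)=\sum_{a=1}^{p-1}\frac ap\left(\frac{qa}{p}-\left\lfloor\frac{qa}{p}\right\rfloor-\frac12\right)
\]
is the Dedekind sum. Modulo $2\Z$ we have $4p\,s(q,p)\equiv\frac{4q}{p}\sum a^2=\frac23q(p-1)(2p-1)$. Therefore $S\equiv\pm\frac23n(p-1)(2p-1)$, and $3$ divides $(p-1)(2p-1)$ whenever it does not divide $p$.
\end{proof}

\section{Lattices of definite traces}\label{lattices}

Let $X$ be a definite trace from $Z$ to $Z'$ with $r$ handles. Since $H_2(X,Z)$ and $H_2(X,Z')$ are torsion-free, the radical of $H_2(X)$ equals both $H_2(Z)$ and $H_2(Z')$. Put
\[
\Lambda=H_2(X)/H_2(Z),\qquad P=H_2(X,Z),\qquad V=\Lambda\otimes\Q,
\]
and give $V$ the positive definite form $\langle x,y\rangle=-x\cdot y$. Then $\Lambda\subset P\subset V$, and $\Lambda$ is the kernel of the boundary map $P\to H_1(Z)$. The lattice $P$ pairs integrally with $\Lambda$. The cores of the handles form a basis of $P$ whose Gram matrix is minus the linking matrix.

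For the rest of this section, suppose that $f\colon Z'\to Z$ is a homeomorphism. Take copies $X[i]$ of $X$ for $i\in\Z$, which we call \emph{blocks}, and glue each to the next by $f$. The union $X[i,j]$ of the blocks from $i$ to $j$ is a definite trace. Its lattice $\Lambda[i,j]$ spans the orthogonal sum $V[i,j]=V[i]\oplus\dots\oplus V[j]$. Let $\Lambda_\infty\subset V_\infty=\bigoplus_iV[i]$ be the union of all these lattices.

\begin{lem}\label{last}
Let $x\in\Lambda_\infty$ have its last nonzero component in $V[j]$. Then this component lies in $P[j]$. If it is the only nonzero component, then $x\in\Lambda[j]$.
\end{lem}

\begin{proof}
The projection of $\Lambda[i,k]$ to $V[k]$ is induced by the map
\[
H_2(X[i,k])\to H_2(X[i,k],X[i,k-1])=P[k],
\]
and its kernel is $\Lambda[i,k-1]$. Discarding blocks from the top one at a time gives the first claim. For the second, turn the trace upside down and discard blocks from the bottom as well.
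\end{proof}

We need two results. The first is Behrens and Golla's extension of the Ozsv\'ath-Szab\'o correction term inequality to manifolds with positive first Betti number.

\begin{thm}[{\cite[Theorem 4.1]{BG18}}]\label{bg}
There is a rational invariant $\delta(Z,\mathfrak t)$ of closed connected 3-manifolds with torsion spin$^c$ structures with the following property. Let $(W,\mathfrak s)$ be a negative semidefinite spin$^c$ cobordism from $(Z,\mathfrak t)$ to $(Z',\mathfrak t')$, with $\mathfrak t$ and $\mathfrak t'$ torsion and $H_1(Z;\Q)\to H_1(W;\Q)$ injective. Then
\[
c_1(\mathfrak s)^2+b_2^-(W)\leq\delta(Z',\mathfrak t')-\delta(Z,\mathfrak t).
\]
\end{thm}

\begin{thm}[\cite{Elk95}]\label{elkies}
If every characteristic vector of a positive definite unimodular lattice of rank $k$ has square at least $k$, then the lattice has an orthonormal basis.
\end{thm}

Note that Theorem~\ref{bg} applies to every definite trace.

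\begin{prop}\label{diagonal}
Let $X$ and $f$ be as above.
\begin{enumerate}
\item The unit vectors of $\Lambda_\infty$ span $V_\infty$. Those in $\Lambda[1,N]$ span a subspace of $V[1,N]$ whose codimension is bounded independently of $N$.
\item Let $\rho\colon\pi_1(X)\to G$ be a surjection to a finite group, and suppose that $f$ lifts to the induced covers $\wt Z'$ and $\wt Z$. Then $H_2(X)$ and $H_2(Z)$ have the same image in $H_2(G)$.
\end{enumerate}
\end{prop}

\begin{proof}
We prove both parts together, taking $G$ trivial for (1).

Fix $N$, and glue the ends of $X[1,N]$ together by $f$ to obtain a closed manifold $\widehat X$. Let $R$ be the primitive closure of the image of $H_2(Z)$ in $H_2(\widehat X)/\Tors$. It is isotropic, so $\widehat\Lambda=R^\perp/R$ is unimodular. Intersection with $Z$ gives an exact sequence
\[
H_2(X[1,N])\to H_2(\widehat X)\to H_1(Z),
\]
and a class is orthogonal to $R$ iff its image in $H_1(Z)$ is torsion. Hence $\Lambda[1,N]$ embeds in $\widehat\Lambda$ with index at most $|\Tors H_1(Z)|$. In particular $\widehat\Lambda$ has rank $Nr$ and is positive definite for $\langle\,,\rangle$.

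Let $\xi$ be a characteristic vector of $\widehat\Lambda$. On $R^\perp$, the functional $\langle\xi,\cdot\rangle$ is congruent mod 2 to the first Chern class of any spin$^c$ structure on $\widehat X$. Since $R^\perp$ is a direct summand, we can change the spin$^c$ structure so that the two are equal on $R^\perp$. Its pullback to $X[1,N]$ then restricts to the same torsion spin$^c$ structure at both ends, and Theorem~\ref{bg} gives $\langle\xi,\xi\rangle\geq Nr$. By Theorem~\ref{elkies}, $\widehat\Lambda$ has an orthonormal basis $e_1,\dots,e_{Nr}$. Let $\mathfrak s$ be the spin$^c$ structure on $X[1,N]$ obtained in this way from $\xi=\sum e_j$.

Because $f$ lifts, van Kampen's theorem gives a homomorphism $\pi_1(X[1,N])\to G$ which on each block is $\rho$ followed by an automorphism of $G$. By Lemma~\ref{lift}, the corresponding cover $\wt X[1,N]$ is a definite trace. Both of its ends are homeomorphic to $\wt Z$. Let $\Lambda'$ be the kernel of
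\[
\Lambda[1,N]\to H_2(G)/\operatorname{im}H_2(Z).
\]
Its index in $\widehat\Lambda$ is at most $k=|\Tors H_1(Z)|\,|H_2(G)|$.

We claim that the number of $e_j$ outside $\Lambda'$ is bounded independently of $N$. Given $\theta\colon\widehat\Lambda/\Lambda'\to\Q/\Z$, let $y_j\in[0,1)$ represent $\theta(e_j)$, and define $y\colon\widehat\Lambda\to\Q$ by $y(e_j)=y_j$. Then $y$ is integral on $\Lambda'$. Classes coming from $H_2(\wt X[1,N])$ vanish in $H_2(G)$, so the pullback of $y$ is realized by an integral cohomology class on $\wt X[1,N]$. Subtract this class from the pullback of $\mathfrak s$. The resulting spin$^c$ structure is torsion on both ends and has
\[
c_1^2+b_2^-=|G|\sum_j\left(1-(1-2y_j)^2\right)=4|G|\sum_jy_j(1-y_j).
\]
By Theorem~\ref{bg}, this is bounded by a constant depending only on $\wt Z$, since $\wt Z$ has finitely many torsion spin$^c$ structures. Each nonzero $y_j$ satisfies $y_j(1-y_j)\geq k^{-2}$, and there are at most $k$ choices of $\theta$. This proves the claim, and with it the second assertion of (1).

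Now choose a basis of $\Lambda$, and let $c$ be the largest square of a basis vector. If $e_j$ has a nonzero component in $V[i]$, then that component pairs to a nonzero integer with some basis vector, and so has square at least $1/c$. Each $e_j$ therefore has at most $c$ nonzero components. For large $N$, it follows that some $\Lambda[i]$ is orthogonal to every $e_j$ outside $\Lambda'$. This $\Lambda[i]$ is then contained in the integer span of unit vectors of $\Lambda'$.

Shifting the blocks gives the first assertion of (1). For (2), we have shown that $H_2(X[i])$ maps into the image of $H_2(Z)$ in $H_2(G)$. The two ends of any block have the same second homology in that block, so this is also the image of the second homology of the incoming end of $X[i]$.
\end{proof}

The following consequence is an argument in the style of Stallings and Dwyer \cite{Sta65,Dwy75}. For a group $\Gamma$ and a fixed prime $\ell$, let $\Gamma_{(1)}=\Gamma$ and $\Gamma_{(k+1)}=\Gamma_{(k)}^\ell[\Gamma,\Gamma_{(k)}]$.

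\begin{cor}\label{lgroups}
Let $X$ be a definite trace from $Z$ to a manifold homeomorphic to $Z$. Suppose that the kernel of $H_1(Z)\to H_1(X)$ has order prime to $\ell$. Then every homomorphism from $\pi_1(Z)$ to a finite $\ell$-group factors through $\pi_1(X)$.
\end{cor}

\begin{proof}
Let $\Pi=\pi_1(Z)$ and $\Gamma=\pi_1(X)$. It suffices to show by induction on $k$ that the surjection $\Pi/\Pi_{(k)}\to\Gamma/\Gamma_{(k)}$ is an isomorphism. Suppose that it is, and call this finite group $G$. The surjection $\pi_1(Z')/\pi_1(Z')_{(k)}\to G$ is a map between groups of the same order, so it too is an isomorphism. Thus $f$ lifts to the $G$-covers, and by Proposition~\ref{diagonal}(2) the groups $H_2(\Pi)$ and $H_2(\Gamma)$ have the same image in $H_2(G)$.

Compare the exact sequence
\[
H_2(\Pi)\to H_2(G)\to\Pi_{(k)}/[\Pi,\Pi_{(k)}]\to H_1(\Pi)
\]
with the one for $\Gamma$. We see that the kernel of the surjection $\Pi_{(k)}/[\Pi,\Pi_{(k)}]\to\Gamma_{(k)}/[\Gamma,\Gamma_{(k)}]$ injects into the kernel of $H_1(\Pi)\to H_1(\Gamma)$, and so has order prime to $\ell$. Tensoring with $\Z_\ell=\Z/\ell\Z$ gives $\Pi_{(k)}/\Pi_{(k+1)}\cong\Gamma_{(k)}/\Gamma_{(k+1)}$.
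\end{proof}

\section{Casson-Gordon signatures of cosmetic surgeries}

We first deduce Theorem~\ref{main} from Theorem~\ref{general}, postponing the case of null-homotopic knots to Section~\ref{nullhomotopic}.

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that a nontrivial surgery on $K\subset Y$ yields $Y'\cong Y$. Write $\pi_1(Y)=\pi_1(F)\rtimes\Z$, where $F$ is a connected fiber. Since $K$ lifts to every $Y_m$, it represents an element of $\pi_1(F)$. Choose a prime $\ell$ not dividing the integer $e$ of Theorem~\ref{general}.

Orientable surface groups are residually $\ell$. So if $K$ is not null-homotopic, it survives in some finite $\ell$-group $\Gamma=\pi_1(F)/\pi_1(F)_{(k)}$. Let $m$ be the order of the automorphism of $\Gamma$ induced by the monodromy. The quotient map to $\Gamma$ extends over $\pi_1(F)\rtimes m\Z$, which contains $\pi_1(Y_m)$. This contradicts Theorem~\ref{general}(2).

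So $K$ is null-homotopic in $Y$, and by symmetry the dual knot is null-homotopic in $Y'$. Proposition~\ref{endgame} now shows that $K$ is trivial.
\end{proof}

The proof of Theorem~\ref{general} concerns a function $Q$ on the finite order characters of $H$, which records the linking numbers of the lifts of $K$. There are three steps.
\begin{enumerate}
\item Casson-Gordon signatures force $Q$ to be positive: Proposition~\ref{positive}.
\item If the quadratic form defined by $Q$ has no short vectors, then the lifts of $K$ have bounded order: Proposition~\ref{criterion}.
\item The function $Q$ is identically 1: Proposition~\ref{Qisone}.
\end{enumerate}

We fix the following notation. Let $M$ be the exterior of $K$, let $Y=M(\alpha)$ and $Y'=M(\beta)$ for distinct slopes $\alpha$ and $\beta$, and let $f\colon Y'\to Y$ be a homeomorphism. Filling along $\lambda$ gives a larger first Betti number than any other filling, so neither slope is $\lambda$. For any other slope $\gamma$, the order of $\Tors H_1(M(\gamma))$ is a constant multiple of $|\gamma\cdot\lambda|$. We can therefore choose signs so that $\alpha$ and $\beta$ are as in \eqref{slopes}. Note that $\lambda$ is homotopic to $K^{\pm p}$ in a neighborhood of $K$. In particular $K$ has finite order in $H_1(Y)$, and so lifts to every $Y_m$.

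Choose primitive classes $\alpha=\gamma_0,\gamma_1,\dots,\gamma_r=\beta$, lying in this order in the cone spanned by $\alpha$ and $\beta$, such that any two consecutive classes form a basis of $H_1(\partial M)$. Attaching a 2-handle along the core of the filling torus of $M(\gamma_{j-1})$ with framing $\gamma_j$ gives a trace to $M(\gamma_j)$. Let $X$ be the composite of these $r$ traces.

In $H_1(M;\Q)$ we have $\gamma_j=c_j\gamma_{j-1}$ with $c_j>0$. So the $j$th handle has rational framing $\pm c_j$, with the same sign for every $j$. After reversing the orientation of $M$ if necessary, $X$ is therefore definite. Its fundamental group is the quotient of $\pi_1(Y)$ by $K$, and also the quotient of $\pi_1(Y')$ by the dual knot $K'$. This identifies $H$ with $H_1(X)/\Tors$ and with $H_1(Y')/\Tors$.

Let $G_m=H/mH$, and denote covers with this deck group by a subscript $m$. The homeomorphism $f$ lifts to $Y'_m\to Y_m$, so $X_m$ is a definite trace by Lemma~\ref{lift}.

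\subsection{Step 1: the signatures vanish}

\begin{lem}\label{three}
If $3$ divides $p$, then $3$ divides $n$. Consequently $S$ is an even integer.
\end{lem}

\begin{proof}
Present $M(\mu)$ by integral surgery on a link in $S^3$, and add the core of the filling torus as one more component. Filling along $a\mu+b\lambda$ corresponds to a symmetric matrix with last diagonal entry $j\pm a/b$, where the integer $j$, the sign, and the other entries are independent of $a/b$. The core is rationally null-homologous in $M(\mu)$. So after an integral change of basis we can split off a fixed zero block, leaving a matrix $B(a/b)$ whose determinant is a nonconstant affine function of $a/b$. This function vanishes at the slope $\lambda$, so $\det B(a/b)=ca/b$ for a constant $c\neq0$.

Suppose that $3\mid p$. Then $q$ and $q+n$ are prime to 3. The matrices $B(p/q)$ and $B(p/(q+n))$ have entries in the localization $\Z_{(3)}$, are congruent mod 3, and present the 3-primary linking forms of $Y$ and $Y'$.

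Such a matrix can be diagonalized over $\Z_{(3)}$, with entries $3^{k_i}u_i$ for units $u_i$. Modulo 3, the product of the $u_i$ with $k_i>0$ is an invariant of the linking form \cite{Wal63}, while the product of those with $k_i=0$ depends only on the matrix mod 3. So the unit parts of our two determinants agree mod 3, which means that $q\equiv q+n \pmod 3$. The last statement follows from Proposition~\ref{local}.
\end{proof}

\begin{lem}\label{chooseA}
There is an integer $d>0$ such that $K$ has order exactly $p$ in $A=H_1(Y)/dH_1(Y)$. The map $H_1(M)\to A$ also induces an isomorphism $H_1(Y')/dH_1(Y')\cong A$.
\end{lem}

\begin{proof}
If $jK=0$ in $H_1(Y)$, then some $\gamma\in H_1(\partial M)$ with $\gamma\cdot\alpha=j$ dies in $H_1(M)$. Such a class is a multiple of $\lambda$, so $p\mid j$.

For a prime $\ell$, let $o_i$ be the order of $K$ in $H_1(Y)/\ell^iH_1(Y)$. Then $o_0=1$ and $o_{i+1}\in\{o_i,\ell o_i\}$. For large $i$, the number $o_i$ is the $\ell$-part of the order of $K$. So some $o_i$ equals the $\ell$-part of $p$, and we let $d$ be the product of the corresponding powers $\ell^i$ over the primes dividing $p$.

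Now $\lambda=\pm pK$ dies in $A$, and hence so does $\beta$. This gives a surjection $H_1(Y')/dH_1(Y')\to A$ between groups of the same order.
\end{proof}

For a given $m$, let $\wt G$ be the image of $H_1(M)$ in $A\times G_m$. It is a quotient of both $H_1(Y)$ and $H_1(Y')$, and $f$ induces an automorphism of it. The image of $H_1(\partial M)$ in $\wt G$ is the cyclic group $\langle K\rangle\cong H_1(\partial M)/\langle\alpha,\lambda\rangle$ of order $p$. Thus $\bar G=\wt G/\langle K\rangle$ is a quotient of $H_1(X)$. Since $f$ need not preserve $\langle K\rangle$, Lemma~\ref{lift} does not apply to this quotient, and we use divisibility instead.

\begin{prop}\label{positive}
For every $m$, the cover of $X$ with deck group $\bar G$ is a definite trace.
\end{prop}

\begin{proof}
Since $f$ permutes the characters of $\wt G$, the sum of $\sigma(Y',\chi)-\sigma(Y,\chi)$ over all of them is zero. Each nontrivial character of $\langle K\rangle$ has $|\bar G|$ extensions to $\wt G$. So Proposition~\ref{local} and \eqref{cgformula} give
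\[
|\bar G|\,S=\sum_{\chi}\left(\sigma_\chi(X)-\sigma(X)\right),
\]
where $\chi$ runs over the characters of $\bar G$.

The cocore of each handle of $X$ and the core of the next form a sphere. These $r-1$ spheres are independent in $H_2(X,Y)$ and form a simply connected chain. They therefore span a negative definite subspace of dimension $r-1$ in each $H_2(X;\C_\chi)$. As the twisted form has rank at most $r$, each term of the sum lies between 0 and 2. The term of the trivial character is 0, so $0\leq S<2$.

By Lemma~\ref{three} we must have $S=0$. So $\sigma_\chi(X)=-r$ for every $\chi$, and the cover has signature $-r|\bar G|$.
\end{proof}

Let $\bar M$ be the $\bar G$-cover of $M$. Choose a component of $\partial\bar M$, and denote the lift of a slope to this component by the same letter as the slope. Each of the $r$ stages of the cover of $X$ is definite. So the lifts of any one $\gamma_j$ span the image of $H_1(\partial\bar M;\Q)$ in $H_1(\bar M;\Q)$. This image has dimension $|\bar G|$, so they form a basis of it. Moreover $\gamma_j=Q_j\gamma_{j-1}$, where multiplication by $Q_j\in\Q[\bar G]$ is minus the linking matrix of the $j$th stage. Setting $Q=Q_1\cdots Q_r$, we obtain
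\begin{equation}\label{defQ}
\beta=Q\alpha\ \text{ in }H_1(\bar M;\Q),\qquad Q(\chi)>0\ \text{ for every character $\chi$ of $\bar G$.}
\end{equation}

If $\chi$ is a finite order character of $H$, then $Q(\chi)$ is characterized by $\beta=Q(\chi)\alpha\neq0$ in $H_1(M;\C_\chi)$, and so does not depend on $m$. At the trivial character it equals 1.

Let $\mathcal K\subset H_1(M_m)$ consist of the classes with a nonzero multiple coming from $\partial M_m$. The quotients of $\mathcal K$ by the lifts of $\alpha$ and by the lifts of $\beta$ are $\Tors H_1(Y_m)$ and $\Tors H_1(Y'_m)$. These have the same order, so the change of basis has determinant one:
\begin{equation}\label{product}
\prod_{\chi\colon G_m\to\C^*}Q(\chi)=1.
\end{equation}

\subsection{Step 2: a criterion for bounded order}

We first need bounds on $Q$ that are uniform in $m$.

\begin{lem}\label{polys}
There are finite sets $\mathcal F,\mathcal F'\subset\Z[H]$ and a constant $C\geq2$ with the following properties.
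\begin{enumerate}
\item Each $a\in\mathcal F$ annihilates the lifts of $K$ in every $H_1(Y_m)$.
\item At each finite order character of $H$, some element of $\mathcal F$ and some element of $\mathcal F'$ are nonzero.
\item For all $a\in\mathcal F$, $a'\in\mathcal F'$ and $\chi$ of finite order,
\[
|a(\chi)|^2\leq C,\qquad |a(\chi)|^2Q(\chi)\leq C,\qquad |a'(\chi)|^2\leq CQ(\chi).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal A=H_1(Y;\Z[H])$, a finitely generated module over a Noetherian ring, and let $\kappa\in\mathcal A$ be the class of a lift of $K$. Take $\mathcal F$ to generate the annihilator of $\kappa$. Then (1) holds.

Given $m$, choose a prime $\ell$ not dividing the order of the lifts of $K$ in $H_1(Y_m)$. This order is finite because $X_m$ is definite. Let $I$ be the kernel of $\Z[H]\to\Z_\ell[G_m]$. For each $j$, the group $\pi_1(Y_m)$ has a quotient with normal subgroup $\mathcal A/I^j\mathcal A$ and factor group $mH$. This quotient is finitely generated and nilpotent, and its torsion is an $\ell$-group, so it is residually $\ell$ \cite{Gru57}.

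Corollary~\ref{lgroups}, applied to $X_m$, now shows that $\kappa\in I^j\mathcal A$ for all $j$. By Krull's intersection theorem, $\kappa$ is annihilated by an element of $1+I$. The value of this element at any character of $G_m$ is congruent to 1 mod $\ell$, and so is nonzero. This proves (2) for $\mathcal F$.

The kernel of $H_1(M;\Z[H])\to\mathcal A$ is generated by $\alpha$. So for $a\in\mathcal F$ we have $a\lambda=c_a\alpha$ for some $c_a\in\Z[H]$, and therefore
\begin{equation}\label{rational}
a(\chi)Q(\chi)=a(\chi)+nc_a(\chi).
\end{equation}
Elements of $\Z[H]$ are bounded on unitary characters, which gives the first two bounds in (3).

Finally, define $\mathcal F'$ in the same way from $K'\subset Y'$. The same argument, with $X_m$ read upside down and $Q$ replaced by $Q^{-1}$, gives the remaining claims.
\end{proof}

For $u\in\Z[G_m]$, let $\|u\|^2$ be the sum of the squares of its coefficients, and define
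\[
E_m(u)=\frac1{|G_m|}\sum_{\chi\colon G_m\to\C^*}Q(\chi)\,|u(\chi)|^2.
\]
Fix $\varepsilon=1/(2C|A|^2)$.

\begin{prop}\label{criterion}
Suppose that $E_m(u)\geq1-\varepsilon$ for every nonzero $u\in\Z[G_m]$. Then $Q(\chi)$ is an algebraic unit for every character $\chi$ of $G_m$, and the lifts of $K$ have order dividing $|A|$ in $H_1(Y_m)$.
\end{prop}

\begin{proof}
Let $\wt M$, $\wt Y$ and $\wt Y'$ be the covers with deck group $\wt G$. The components of $\partial\wt M$ are indexed by $\bar G$, and on each of them the lifts of $\alpha$ and $\lambda$ form a basis. Let $W$ be the trace from $\wt Y$ to $\wt Y'$ given by the sequence of slopes
\[
\alpha,\ \alpha+\lambda,\ \dots,\ \alpha+n\lambda=\beta
\]
on every component. The stabilizer of a component acts on it by translations, and these extend over the handles through the standard torus action on $D^2\times D^2$. So $\wt G$ acts on $W$, extending the deck transformations of the ends.

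We can also describe $W$ as the trace of $n$ parallel copies of $\lambda$ on each component of $\partial\wt M$, each framed by $-1$ relative to that torus. The group $\langle K\rangle$ acts trivially on $H_1(\partial\wt M)$, so by transfer the relation \eqref{defQ} also holds in $H_1(\wt M;\Q)$. That is, $\lambda=\eta\alpha$ with $\eta=(Q-1)/n$. Minus the linking matrix of $W$ is therefore the $n\times n$ matrix over $\Q[\bar G]$ with entries $\delta_{jk}+\eta$. Its eigenvalues are among 1 and the numbers $Q(\chi)$, so $W$ is definite.

We now apply Section~\ref{lattices} to $W$ and a lift of $f$. Stabilizers act on their handles through a connected group, so $P\cong\Z[\bar G]^n$ as a $\wt G$-module. Let $B$ be the kernel of $\wt G\to G_m$. It embeds in $A$ and contains $\langle K\rangle$. Put $b=|B|/p$. The invariant lattice $P^B$ has a basis consisting of sums of $b$ cores, which identifies it with $\Z[G_m]^n$. For $w=(w_1,\dots,w_n)\in P^B$ and $u=\sum w_j$, the linking matrix gives
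\begin{equation}\label{norm}
\frac{\langle w,w\rangle}{b}=\sum_j\|w_j\|^2+\frac{E_m(u)-\|u\|^2}{n}
=\frac1n\sum_{j<k}\|w_j-w_k\|^2+\frac1nE_m(u).
\end{equation}
The boundary of $w$ in $H_1(\wt Y)$ is the transfer of $\pm uK\in H_1(Y_m)$. We record two consequences.

\smallskip
\noindent{\bf (a)} \emph{Every nonzero $w\in P^B$ has square at least $b(1-\varepsilon)$.}
If $u=0$, then \eqref{norm} equals $\sum\|w_j\|^2\geq1$. If all the $w_j$ are equal, it equals $nE_m(w_1)$. Otherwise at least $n-1$ of the differences $w_j-w_k$ are nonzero, and it is at least $(n-\varepsilon)/n$.

\smallskip
\noindent{\bf (b)} \emph{The space $V^B$ is spanned by vectors of $\Lambda\cap V^B$ of square at most $bC$.}
For $g\in G_m$, take the vectors with one entry $g$, one entry $-g$ and all others zero, together with the vectors $(ga,0,\dots,0)$ for $a\in\mathcal F$. The three parts of Lemma~\ref{polys} show respectively that these lie in $\Lambda$, span $V^B$, and satisfy the bound.

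\smallskip
The automorphism of $\wt G$ induced by $f$ preserves $B$. So $B$ acts on the infinite stack of copies of $W$, preserving each block, and the shift normalizes this action. By Proposition~\ref{diagonal}(1), the unit vectors of $\Lambda_\infty$ give an orthonormal basis of $V_\infty$, which $B$ permutes up to sign. Hence $V_\infty^B$ has an orthogonal basis consisting of signed sums over certain orbits, which we call \emph{orbit sums}. The square of an orbit sum is the size of its orbit. By Lemma~\ref{last} and (a), this integer exceeds $b-1$, and so is at least $b$.

We claim that it is exactly $b$. By Proposition~\ref{diagonal}(1), the unit vectors of $\Lambda[1,N]$ contribute at least $N\dim V^B-O(1)$ orbit sums. The total size of their orbits is at most $N\dim V=Nb\dim V^B$. If one orbit sum had square greater than $b$, then $N-O(1)$ distinct shifts of its orbit would lie in $\Lambda[1,N]$. The total size would then be at least $Nb\dim V^B+N-O(1)$, which is impossible for large $N$.

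By Lemma~\ref{last} and (a) again, any component $v$ of an orbit sum other than the last nonzero one has square at most $b\varepsilon$. The pairings of $v$ with the vectors in (b) are integers whose squares are at most $b^2C\varepsilon<1$. So $v=0$, and by Lemma~\ref{last} each orbit sum lies in a single $\Lambda[j]$.

Thus $V^B$ has an orthogonal basis of vectors $x_i\in\Lambda$ of square $b$. Each $x_i$ is $B$-invariant and pairs integrally with the cores, so its pairing with any vector of $P^B$ is divisible by $b$. It follows that the $x_i$ form a basis of $P^B$.

The form \eqref{norm} is therefore integral and unimodular, and its eigenvalues $Q(\chi)$ are units. Also $P^B\subset\Lambda$, so the transfer of a lift of $K$ vanishes in $H_1(\wt Y)$. Projecting back to $Y_m$ shows that $|B|$, and hence $|A|$, annihilates this lift.
\end{proof}

\subsection{Step 3: $Q$ is identically 1}

\begin{lem}\label{largeprime}
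The hypothesis of Proposition~\ref{criterion} holds when $m$ is a sufficiently large prime.
\end{lem}

\begin{proof}
Let $m>C^2$ be prime, and let $u\in\Z[G_m]$ be nonzero with $E_m(u)\leq1$. By Lemma~\ref{polys}(2) there is $a'\in\mathcal F'$ with $v=a'u\neq0$. Parseval's identity and Lemma~\ref{polys}(3) give $\|v\|^2\leq CE_m(u)\leq C$. So $v$ is supported on at most $C$ elements of $G_m$.

Any $m-1$ distinct $m$th roots of unity are linearly independent over $\Q$. So $v(\chi)\neq0$ whenever $\chi$ is injective on the support of $v$. Two given elements of $G_m$ have the same value under a fraction $1/m$ of the characters. The set $\Omega$ of characters at which $u$ vanishes therefore has density
\[
z=|\Omega|/|G_m|\leq C^2/m.
\]

The set $\Omega$ is a union of Galois orbits. So $\prod_{\chi\notin\Omega}u(\chi)$ is a nonzero integer. On each Galois orbit in $\Omega$ some $a\in\mathcal F$ is nonzero, and the product of its values over that orbit is likewise a nonzero integer. Lemma~\ref{polys}(3) then gives $\prod_{\chi\in\Omega}Q(\chi)\leq C^{|\Omega|}$. Combining this with \eqref{product}, we obtain
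\[
\prod_{\chi\notin\Omega}Q(\chi)\,|u(\chi)|^2\geq C^{-|\Omega|}.
\]
By the inequality of arithmetic and geometric means, $E_m(u)\geq(1-z)\,C^{-z/(1-z)}$. This bound tends to 1 as $m\to\infty$, uniformly in $u$.
\end{proof}

We use the following theorem on the growth of cyclic resultants, familiar from the homology of branched covers of knots.

\begin{thm}[\cite{GS91}; see also \cite{Ril90}]\label{growth}
If $g\in\Z[t]$ does not vanish at any root of unity, then $\prod_{\zeta^m=1}|g(\zeta)|^{1/m}$ converges to the Mahler measure of $g$ as $m\to\infty$.
\end{thm}

\begin{prop}\label{Qisone}
We have $Q(\chi)=1$ for every finite order character $\chi$ of $H$.
\end{prop}

\begin{proof}
Every such character has the form $\zeta^\phi$, where $\phi\colon H\to\Z$ is a homomorphism and $\zeta$ is a root of unity. Fix $\phi$. By \eqref{rational} and Lemma~\ref{polys}(2), there is a rational function $R\in\Q(t)$ with $R(\zeta)=Q(\zeta^\phi)$ for every root of unity $\zeta$. In particular $R$ has no zero or pole at a root of unity. By Lemma~\ref{largeprime} and Proposition~\ref{criterion}, $R(\zeta)$ is a unit whenever the order of $\zeta$ is a large prime $m$.

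Write $R=t^j\,cg/(c'h)$, where $c,c'$ are nonzero integers and $g,h\in\Z[t]$ are primitive, coprime and nonzero at $t=0$. The ideal $(g,h)$ contains a nonzero integer $k$. For $\zeta$ of large prime order $m$, the numbers $cg(\zeta)$ and $c'h(\zeta)$ are associates. So $g(\zeta)$ and $h(\zeta)$ both divide $cc'k$.

On the other hand, let $\ell$ be a prime dividing $cc'k$. The reduction of $gh$ mod $\ell$ is nonzero, so it has no root of order $m$ in $\overline{\mathbb F}_\ell$ once $m$ is large. Thus $g(\zeta)h(\zeta)$ is prime to $cc'k$, and is therefore a unit.

It follows that $\prod_{\zeta^m=1}|g(\zeta)h(\zeta)|=|g(1)h(1)|$ for all large primes $m$. By Theorem~\ref{growth}, $gh$ has Mahler measure 1. By Kronecker's theorem all of its roots are roots of unity, so it has no roots and $R$ is a monomial. Since $R(1)=1$ and $R$ is positive at all roots of unity, $R=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
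By Proposition~\ref{Qisone}, $E_m(u)=\|u\|^2$ for all $m$. So Proposition~\ref{criterion} applies to every $m$, and gives (1) with $e=|A|$. The kernel of $H_1(Y_m)\to H_1(X_m)$ is generated by the lifts of $K$, which are null-homotopic in $X_m$. So (2) follows from Corollary~\ref{lgroups}.
\end{proof}

\section{Null-homotopic knots in fibered 3-manifolds}\label{nullhomotopic}

It remains to treat null-homotopic knots. This uses sutured manifold theory, as in the earlier work of Boileau and Wang \cite{BW96} and Lackenby \cite{Lac97}.

Following Gabai, call a compact connected 3-manifold $J$ an \emph{$I$-cobordism} if it has two boundary components and the first homology of each injects into $H_1(J)$. If one component is a torus, then by duality so is the other, and the two have the same image in $H_1(J;\Q)$.

\begin{thm}[{\cite[Corollary 2.4]{Gab87}}]\label{gabai}
Let $M$ be a compact irreducible 3-manifold with boundary a torus, and let $\Sigma\subset M$ be a closed incompressible norm-minimizing surface representing a nonzero class in $H_2(M,\partial M)$. Suppose that every $I$-cobordism in $M-\Sigma$ with $\partial M$ as one boundary component is a collar. Then $\Sigma$ is incompressible and norm-minimizing in all but at most one Dehn filling of $M$.
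\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{Ni11a}}]\label{ni}
Let $F$ be a closed oriented surface. If a nontrivial surgery on $K\subset F\times I$ yields $F\times I$, then $K$ can be isotoped so that its projection to $F$ has at most one crossing.
\end{thm}

\begin{prop}\label{endgame}
Let $Y$ be a fibered 3-manifold, and suppose that a nontrivial surgery on $K\subset Y$ yields $Y'\cong Y$. If $K$ and the dual knot $K'\subset Y'$ are both null-homotopic, then $K$ is trivial.
\end{prop}

\begin{proof}
As before, write $Y=M(\alpha)$ and $Y'=M(\beta)$. Note that $Y$ is prime and that $\pi_1(Y)$ is torsion-free.

If $M$ is reducible, then $M=M_0\#Z$ with $Z$ closed and different from $S^3$. By primeness $M_0(\alpha)\cong M_0(\beta)\cong S^3$, so $K$ is trivial by Theorem~\ref{gl}. We now suppose that $M$ is irreducible and derive a contradiction.

Both $\pi_1(Y)$ and $\pi_1(Y')$ equal the quotient of $\pi_1(M)$ by the normal closure of $\pi_1(\partial M)$. Let $\phi\in H^1(M)$ be the restriction of the class of a fibration of $Y$ with connected fiber $F$ of genus $g$. Then $\phi$ extends over $Y'$ and has kernel $\pi_1(F)$ there too. So it is the class of a fibration of $Y'$ with the same fiber, by Stallings' theorem \cite{Sta62}. (For $g=0$ this is immediate.) Since $\phi$ vanishes on $\partial M$, it is dual to a closed incompressible norm-minimizing surface $\Sigma\subset M$ with no sphere components.

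We first arrange the hypothesis of Theorem~\ref{gabai}. Suppose that $J\subset M-\Sigma$ is an $I$-cobordism from $\partial M$ to a torus $T$ that is not a collar, and let $M_1$ be the closure of $M-J$. The torus $T$ is incompressible in $J$. It is also incompressible in $M_1$, because $M$ is irreducible and $M_1$ contains a closed nonseparating surface, and so is not a solid torus.

The knot $K$ has infinite order in $H_1(J(\alpha))$ but is null-homotopic in $Y$, so $T$ must compress in $J(\alpha)$. Thus $J(\alpha)$ is the connected sum of a solid torus, with meridian $\alpha_1$ say, and a closed manifold $Z$. Since $Y=M_1(\alpha_1)\#Z$ is prime and $b_1(M_1(\alpha_1))>0$, we have $Z=S^3$. Likewise $J(\beta)$ is a solid torus with some meridian $\beta_1$.

In $H_1(J;\Q)$ the slopes $\alpha_1$ and $\beta_1$ are nonzero multiples of $\alpha$ and $\beta$, so they are distinct. The new cores have nonzero powers that are null-homotopic, and so are null-homotopic themselves. We may therefore replace $M$ by the irreducible manifold $M_1$. By Haken finiteness this process stops.

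Theorem~\ref{gabai} now shows that $\Sigma$ is incompressible and norm-minimizing in one of $Y$ and $Y'$. This is impossible in $S^1\times S^2$, so $g\geq1$ and $\Sigma$ has Thurston complexity $2g-2$. Each component of $\Sigma$ lifts to the infinite cyclic cover $F\times\R$ of $Y$, where it represents $0$ or $\pm[F]$. So some component $\Sigma_0$ is dual to $\phi$ and maps to $F$ with degree one. Its genus is then at least $g$, and so exactly $g$.

A connected genus $g$ surface dual to $\phi$ is isotopic to a fiber, in both $Y$ and $Y'$. Cutting along $\Sigma_0$, we see that $K$ is a null-homotopic knot in $F\times I$ with a nontrivial surgery yielding $F\times I$.

By Theorem~\ref{ni}, $K$ has a projection to $F$ with at most one crossing. If there is no crossing, then the projection bounds a disc. If there is one, then it consists of two simple loops $x$ and $y$ with $xy=1$ in $\pi_1(F)$. Its regular neighborhood is a pair of pants with boundary curves $x$, $y$ and $xy^{-1}=x^2$. A simple closed curve on an orientable surface cannot represent the square of a nontrivial element. So all three boundary curves bound discs, and since $g\geq1$ the projection lies in a disc. In either case $K$ lies in a ball, contradicting the irreducibility of $M$.
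\end{proof}

\end{document}
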